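\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{notation}{Notation}[section]
\newtheorem{definition}[notation]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[notation]{Theorem}
\newtheorem{theoremi}{Theorem}
\newtheorem{lemma}[notation]{Lemma}
\newtheorem{proposition}[notation]{Proposition}
\newtheorem{fact}[notation]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[notation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sL}{\mathsf{L}}
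\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\tB}{\widetilde{B}}

\begin{document}
\title[Positivity beyond the simply-laced types]{Non-symmetric quiver Hecke algebras and the positivity of the transition matrices from canonical bases to PBW bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra. In the first half of this paper we specialize simple modules over the quiver Hecke algebra of a simply-laced unfolding of $\g$, and deduce that every quantum cluster monomial of $A_q(\mathfrak n)$ is the class of a real simple module. In the second half we determine the remaining elements of the dual canonical basis in type $B_3$ and show that they too are classes of simple modules. It follows that the transition matrices from the canonical basis to all PBW bases, known to be positive in type $ADE$, are also positive in types $B_2$ and $B_3$. Moreover, $A$, $D$, $E$, $B_2$, $B_3$ are exactly the finite types in which the comultiplication has positive structure constants, and exactly those in which the simple modules give the dual canonical basis. The negative constants in the other types are exhibited in the Appendix.
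\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\begin{notation}
We write $\N=\{0,1,2,\dots\}$. Dynkin diagrams are numbered as in Bourbaki, so $B_n$ has exactly one short simple root.
\end{notation}

Let $\g$ be a complex simple Lie algebra and $\{G(b)\}_{b\in B(\infty)}$ the canonical basis of $U_q(\mathfrak n^-)$. A reduced word $\mathbf i$ of the longest element $w_0$ of the Weyl group defines a PBW basis $\{F_{\mathbf i}^{\mathbf d}\}$, normalized as in \cite[\S5]{O}. Write
\[
G(b)=\sum_{\mathbf d}\zeta^b_{\mathbf i,\mathbf d}\,F_{\mathbf i}^{\mathbf d},\qquad \zeta^b_{\mathbf i,\mathbf d}\in\Z[q].
\]

\begin{fact}[\cite{L1} for adapted words; \cite{Ka}, \cite{M1}, \cite{O}]\label{f:ade}
If $\g$ is of type $ADE$, then $\zeta^b_{\mathbf i,\mathbf d}\in\N[q]$ for all $b,\mathbf i,\mathbf d$.
\end{fact}

Oya obtains this from a formula which holds in every type. Let $e_i'$ be Kashiwara's $q$-derivation, and define $\widehat d^{\,i,p}_{b,b'}$ by $(e_i')^pG(b)=\sum_{b'}\widehat d^{\,i,p}_{b,b'}G(b')$. Up to powers of $q$, these are structure constants of the comultiplication.

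\begin{fact}[{\cite[Theorem A.6]{O}}]\label{f:oya}
Each $\zeta^b_{\mathbf i,\mathbf d}$ is a power of $q$ times a finite sum of products of constants $\widehat d^{\,i,p}_{b',b''}$.
\end{fact}

In type $ADE$ the structure constants are positive by a geometric theorem of Lusztig \cite{L2}. We determine all finite types in which they are positive.

Let $R$ be the quiver Hecke algebra of $\g$ over $\C$. Its Grothendieck ring is the quantum cluster algebra $A_q(\mathfrak n)$, the graded dual of $U_q(\mathfrak n^-)$. A simple module $M$ is \emph{real} if the convolution $M\circ M$ is simple. Our main tool holds in every finite type.

\begin{theoremi}\label{t1}
Every quantum cluster monomial of $A_q(\mathfrak n)$ is the class of a real simple $R$-module.
\end{theoremi}

This is Theorem \ref{t:cluster} in the text. The next two results are proved together as Theorem \ref{t:main}.

\begin{theoremi}\label{t2}
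The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\g$ is of type $A$, $D$, $E$, $B_2$ or $B_3$.
\item[(b)] The classes of the self-dual simple $R$-modules form the dual canonical basis.
\item[(c)] The structure constants of the product in the dual canonical basis (that is, of the comultiplication in the canonical basis) lie in $\N[q^{\pm1}]$.
\end{itemize}
When they hold, the structure constants of the multiplication in the canonical basis also lie in $\N[q^{\pm1}]$.
\end{theoremi}

\begin{theoremi}\label{t3}
If $\g$ is of type $A$, $D$, $E$, $B_2$ or $B_3$, then $\zeta^b_{\mathbf i,\mathbf d}\in\N[q]$ for all $b$, all reduced words $\mathbf i$ and all $\mathbf d$.
\end{theoremi}

The essential new case is $B_3$, since the canonical basis of type $B_2$ was computed by Xi \cite{X}. In type $B_3$ there are infinitely many clusters, and there are basis elements which are not real \cite{Le}. Using sheaves on a weighted projective line, we show that each dual canonical basis element is a cluster monomial, or a cluster monomial times a Chebyshev polynomial attached to a Kronecker subquiver. We then realize the Chebyshev polynomials as symmetric powers of a simple module. This works because, in type $B_3$, all these Kronecker subquivers join two \emph{long} vertices. In the remaining non-simply-laced types, a Kronecker subquiver on two \emph{short} vertices produces a negative structure constant.

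The earlier extensions of Fact \ref{f:ade} known to us, such as \cite{M2} in affine type and \cite{FH} for tensor products, concern symmetric Cartan data. Theorem \ref{t1} for symmetric types is due to Kang, Kashiwara, Kim and Oh \cite{KKKO}; see \cite{KKOP3} for the initial seeds in general. That cluster monomials are dual canonical in all types is due to Qin \cite{Q1} (see also \cite{M3}), and we rely on this. Negative constants for the multiplication were found by Yamane, and by Tsuchioka in types $G_2$, $C_3$, $B_4$ \cite{T}. So the failure of positivity in those types is not a new phenomenon, although the Appendix derives it uniformly. We also borrow several ideas: the unfurling of quiver Hecke algebras \cite{W}, affinizations and $R$-matrices \cite{KP}, the link between canonical bases and tubular algebras \cite{GLS}, and symmetric group actions on powers of an imaginary module \cite{KM}.

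Theorem \ref{t2} is a complete classification, but we do not claim that Theorem \ref{t3} is one, because negative terms may cancel in the sums of Fact \ref{f:oya}. It is stated in \cite{O} that the positivity of the $\zeta^b_{\mathbf i,\mathbf d}$ fails in general. We do not decide for which of the types $B_n$ ($n\ge4$), $C_n$ ($n\ge3$), $F_4$, $G_2$ it fails.

\section{Preliminaries I: the dual canonical bases and the quiver Hecke algebras}

\subsection{The dual canonical bases}

\begin{notation}
Let $\A^\circ$ be the integral form of $A_q(\mathfrak n)$ over $\Z[q^{\pm1/2}]$. We rescale its weight spaces by powers of $q^{1/2}$, as in \cite{Q1}, so that the dual bar involution is an anti-automorphism. By \cite{GY}, $\A^\circ$ is a quantum cluster algebra. Let $\A$ be its localization at the frozen variables.

A seed consists of variables $X_j$ ($j\in J$) and a matrix $\tB=(b_{jk})$ of full rank, whose columns are indexed by the mutable vertices. For $m\in\Z^J$, let $X^m$ be the bar-invariant monomial, and put $Y_k=X^{\tB e_k}$. We call $m$ and $X^m$ \emph{regular} if $m_j\ge0$ for all mutable $j$. The regular monomials of all seeds are the cluster monomials of $\A$.

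A reduced word $(i_1,\dots,i_N)$ of $w_0$ gives a seed of quantum minors with $J=\{1,\dots,N\}$. The vertex $k$ is mutable if the letter $i_k$ has a next occurrence $k^+$. Among mutable vertices there are simple arrows $k^+\to k$, and arrows $k\to l$ whenever $k<l<k^+<l^+$ and $i_k,i_l$ are adjacent. An arrow $k\to l$ means $b_{kl}>0$. For the second kind, $|b_{kl}|$ and $|b_{lk}|$ equal $|a_{i_ki_l}|$ and $|a_{i_li_k}|$, where $(a_{ij})$ is the Cartan matrix. The overall sign of $\tB$ will not matter.
\end{notation}

Let $\bL$ be the basis of $\A$ formed by the dual canonical basis elements times Laurent monomials in the frozen variables, normalized to be bar-invariant.

\begin{fact}[{\cite{Q1}, \cite[\S3]{Q2}}]\label{f:qin}
The basis $\bL$ contains all cluster monomials. For each seed, it can be indexed as $\{L_g\}_{g\in\Z^J}$ so that the following hold.
\begin{itemize}
\item[(i)] $L_g=\sum_{0\le n\le n(g)}c_nX^{g+\tB n}$ with $c_0=c_{n(g)}=1$. The function $n(\cdot)$ extends to a continuous, positively homogeneous function on $\mathbb R^J$.
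\item[(ii)] Under the mutation at $k$, the degree $g$ changes to $g'$, where $g'_k=-g_k$ and $g'_j=g_j+(b_{jk})_+(g_k)_+-(-b_{jk})_+(-g_k)_+$ for $j\neq k$.
\item[(iii)] $\langle X_jL_g\rangle\in L_{g+e_j}+\sum_{g'}\mathfrak m\,L_{g'}$. Here $\langle\cdot\rangle$ rescales the leading coefficient to $1$, and $\mathfrak m$ is $q^{1/2}\Z[q^{1/2}]$ or its bar image, according to conventions.
\end{itemize}
\end{fact}

\subsection{The quiver Hecke algebras}
Let $I$ index the simple roots. We define $R$ by the polynomials $Q_{ij}(u,v)=\pm(u^{-a_{ij}}-v^{-a_{ji}})$ for adjacent $i,j$, and $Q_{ij}=1$ for other $i\ne j$. Its polynomial generators are called \emph{dots}. A dot of colour $i$ has degree $(\alpha_i,\alpha_i)=2d_i$, where $d_i=1$ for short roots. The convolution $M\circ N$ is the direct sum of copies $\tau_w(M\otimes N)$ of $M\otimes N$, indexed by shuffles $w$. Up to grading shifts, simple graded modules are self-dual, and $(M\circ N)^*\cong N^*\circ M^*$.

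\begin{fact}\label{f:klr}
\begin{itemize}
\item[(i)] The Grothendieck ring of finite-dimensional graded $R$-modules is $\A^\circ$, and the classes of the self-dual simple modules form a bar-invariant basis. Dually, the projective modules categorify $U_q(\mathfrak n^-)$ \cite{KL,R}. At $q=1$ the class of a module is its ungraded character, and the simple classes remain linearly independent.
\item[(ii)] The variables of the seed of a reduced word are classes of simple modules \cite{KKOP1}. The convolution of a frozen one with any simple module is simple \cite[\S5]{KKOP2}.
\item[(iii)] In type $ADE$, the self-dual simple modules give the dual canonical basis \cite{R,VV}.
\end{itemize}
\end{fact}

By (ii), the simple classes times Laurent monomials in the frozen variables form a bar-invariant basis $\bS$ of $\A$, with structure constants in $\N[q^{\pm1/2}]$. Condition (b) of Theorem \ref{t2} says that $\bS=\bL$.

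\subsection{Unfolding}
Suppose that $\g$ is not simply laced, and let $r\in\{2,3\}$ be the largest $d_i$. Put $\tilde I=\{(i,\epsilon)\in I\times\C\mid\epsilon^{r/d_i}=1\}$. Join $(i,\epsilon)$ and $(j,\epsilon')$ if $i\ne j$ and $Q_{ij}(\epsilon,\epsilon')=0$. For $B_n,C_n,F_4,G_2$ this gives $D_{n+1},A_{2n-1},E_6,D_4$ respectively. Objects of this type carry a tilde.

Multiplying $\epsilon$ by a primitive $r$-th root of unity at the short vertices defines a diagram automorphism $\sigma$, with $\g=\tilde\g^\sigma$. At $q=1$, restriction of functions is a ring homomorphism $\pi:\tilde\A\to\A$. On characters, it forgets the labels $\epsilon$.

\begin{fact}[\cite{De}]\label{f:dem}
Replace each letter of a reduced word by its $\sigma$-orbit, and each mutation by the mutations along an orbit. This attaches to every seed $t$ of $\A$ a seed $\tilde t$ of $\tilde\A$ whose variables are permuted by $\sigma$. If $j',k'$ lie over $j,k$, then $\pi(\tilde X_{j'})=X_j$. For fixed $k'$, the entries $\tilde b_{j'k'}$ with $j'$ over $j$ have the same sign, and their sum is $b_{jk}$.
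\end{fact}

\begin{fact}[\cite{W}]\label{f:web}
There is an exact monoidal equivalence $\mathcal F$ between the following two categories: the finite-dimensional $\tilde R$-modules with nilpotent dots, and the finite-dimensional ungraded $R$-modules on which the eigenvalues $\epsilon$ of the dots of colour $i$ satisfy $(i,\epsilon)\in\tilde I$. It identifies the weight space of a word $((i_1,\epsilon_1),\dots,(i_n,\epsilon_n))$ with the generalized $(\epsilon_1,\dots,\epsilon_n)$-eigenspace in the weight space of $(i_1,\dots,i_n)$.
\end{fact}

\section{The specialization of simple modules}

\begin{definition}
Let $\tilde M$ be a finite-dimensional graded $\tilde R$-module, and let $z$ have degree $1$. A \emph{lattice} of $\tilde M$ is a graded $R[z]$-module $\sM$, free of finite rank over $\C[z]$, with $\sM_1\cong\mathcal F\tilde M$. Here $\sM_a=\sM/(z-a)\sM$.
\end{definition}

Lattices exist. Indeed, let a homogeneous $u\in R$ act on $(\mathcal F\tilde M)[z^{\pm1}]$ as $z^{\deg u}u$, and take the $R[z]$-submodule generated by $\mathcal F\tilde M$. It is finitely generated over $\C[z]$, because the grading of $R$ is bounded below in each weight. The convolution of lattices over $\C[z]$ is a lattice of the convolution. At $q=1$, the graded module $\sM_0$ has class $\pi[\tilde M]$.

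For $a\ne0$, $\sM_a$ is the twist of $\sM_1$ by the automorphism $u\mapsto a^{\deg u}u$. Hence, for every $a$, the $(r/d_i)$-th power of a dot of colour $i$ has the single eigenvalue $a^{2r}$ on $\sM_a$. If $\tilde M$ is simple and $\xi^{2r}=1$, a comparison of characters gives
\begin{equation}\label{e:twist}
\sM_\xi\cong\mathcal F(\sigma^j\tilde M)\quad\text{for some }j.
\end{equation}

The intertwiners of $R$ define homomorphisms $\sU_{M,N}:M\circ N\to N\circ M$ \cite[\S1]{KP}. They are natural, compatible with convolution in each argument, and satisfy the braid relation. The composite $\sU_{N,M}\sU_{M,N}$ is induced by a central element acting on $M\otimes N$. On each weight space, this element is a product of terms $Q_{ij}(x,x')$, with $x$ a dot on $M$ and $x'$ a dot on $N$. Therefore
\begin{equation}\label{e:generic}
\sU_{\sM_a,\sN_{a'}}\text{ is invertible whenever }a^{2r}\ne a'^{\,2r}.
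\end{equation}
Regard $\sU_{\sM,\sN}$ as a matrix over $\C[z,z']$ in homogeneous bases. Let $\sR_{\sM,\sN}(z,z')$ be its quotient by the greatest common divisor of its entries. By homogeneity, $\sR_{\sM,\sN}$ is non-zero at every point other than the origin.

\begin{lemma}\label{l:spec}
\begin{itemize}
\item[(i)] If $\tilde M\circ\sigma^j\tilde N$ is simple for all $j$, then $\sR_{\sM,\sN}$ is an isomorphism.
\item[(ii)] If $\sR_{\sM,\sM}(0,0)$ is a non-zero scalar, then $\sM_0$ is simple.
\item[(iii)] If $\tilde M\circ\sigma^j\tilde M$ is simple for all $j$, then $\sM_0$ is simple.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $(a,a')\ne(0,0)$. If $a^{2r}\neq a'^{\,2r}$, then $\sR_{\sM,\sN}(a,a')$ is invertible by \eqref{e:generic}. Otherwise $\sM_a\circ\sN_{a'}$ is simple by \eqref{e:twist}, so the non-zero map $\sR_{\sM,\sN}(a,a')$ is again invertible. Thus $\det\sR_{\sM,\sN}$ has no zero in $\C^2\setminus\{0\}$, and is a non-zero constant.

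(ii) Let $N$ be a submodule of $M=\sM_0$. By naturality, $\sU_{M,\sM}$ maps $N\circ\sM$ into $\sM\circ N$. By \eqref{e:generic}, it is a non-zero multiple of $\sR_{\sM,\sM}(0,z')$. Since $\sM\circ(M/N)$ is free over $\C[z']$, the map $\sR_{\sM,\sM}(0,z')$ also sends $N\circ\sM$ into $\sM\circ N$. Setting $z'=0$ gives $N\circ M\subset M\circ N$. The component of the trivial shuffle gives $N\otimes M\subset M\otimes N$, so $N=0$ or $N=M$.

(iii) For $a\ne0$, $\sR_{\sM,\sM}(a,a)$ is an endomorphism of a simple module, hence a scalar. So $\sR_{\sM,\sM}(0,0)$ is a scalar. It is non-zero by (i), and (ii) applies.
\end{proof}

\begin{lemma}\label{l:quant}
Suppose that the cluster monomials of a seed lie in $\bS$. If $S\in\bS$ equals a sum $\sum_mX^m$ of distinct Laurent monomials at $q=1$, then $S=\sum_mX^m$ in $\A$.
\end{lemma}

\begin{proof}
Choose a regular $m_0$ such that all $m_0+m$ are regular. The product $X^{m_0}S$ is a positive combination of elements of $\bS$, and at $q=1$ it equals $\sum X^{m_0+m}$. Hence $S=\sum q^{s_m}X^m$, and bar-invariance gives $s_m=0$.
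\end{proof}

\begin{theorem}\label{t:cluster}
In every finite type, all cluster monomials lie in $\bS$.
\end{theorem}

\begin{proof}
In type $ADE$ this follows from Facts \ref{f:qin} and \ref{f:klr}(iii), so assume that $\g$ is not simply laced. Let $t$ be a seed. For each vertex $j$, choose a vertex of $\tilde t$ over it, and a lattice of the corresponding simple $\tilde R$-module. Let $M_j$ be its fibre at $z=0$.

Any convolution of these lattices is a lattice of a cluster monomial $\tilde M$ of $\tilde t$. All $\sigma^j\tilde M$ are cluster monomials of the same seed. By Lemma \ref{l:spec}(iii), every convolution of the $M_j$ is therefore simple. At $q=1$ we have $[M_j]=X_j$ by Fact \ref{f:dem}.

It remains to show that $[M_j]=X_j$ in $\A$, up to a grading shift. For the initial seed this is Fact \ref{f:klr}(ii). It is preserved under mutation by Lemma \ref{l:quant}, since the new variable is a sum of two distinct Laurent monomials in the old ones.
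\end{proof}

\section{Preliminaries II: Kronecker pairs and a weighted projective line}

\subsection{Kronecker pairs}
In this subsection $\g$ is of any finite type.

\begin{definition}\label{d:kron}
A \emph{Kronecker pair} in a seed is a pair of mutable vertices, labelled $0,1$, with $b_{01}=-b_{10}=2$. It is \emph{special} if $b_{j0}=-b_{j1}\ge0$ for every other mutable $j$. A \emph{coefficient} is a monomial $X^m$ with $m_0=m_1=0$. Define
\[
p=X^{2e_1+\tB e_0},\qquad Z=X^{2e_1-2e_0+\tB(e_0+e_1)},
\]
\[
\theta=X^{e_1-e_0}+X^{e_1-e_0+\tB e_0}+X^{e_1-e_0+\tB(e_0+e_1)},
\]
\[
U_{-1}=0,\qquad U_0=1,\qquad U_{k+1}=\theta U_k-ZU_{k-1}.
\]
For a coefficient $X^m$, we write $X^mU_k$ for the bar-invariant rescaling of the product.
\end{definition}

Both $p$ and $Z$ are coefficients. At $q=1$, define $x_j$ ($j\in\Z$) by $x_0=X_0$, $x_1=X_1$ and $\theta x_j=x_{j+1}+Zx_{j-1}$. Induction gives
\begin{gather}
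x_{j-1}x_{j+1}=x_j^2+Z^{j-1}p,\qquad x_1x_{-k-1}-x_0x_{-k}=Z^{-k-1}p\,U_k,\label{e:k1}\\
x_0U_k=\sum_{i=0}^kZ^ix_{k-2i},\qquad x_j=x_1U_{j-1}-Zx_0U_{j-2}\quad(j\ge1).\label{e:k2}
\end{gather}
Thus, up to coefficients, the $x_j$ are the cluster variables obtained by mutating at $0$ and $1$. For a special pair, $p$ is regular, $Z$ involves only frozen variables, and the $x_j$ are cluster variables up to frozen factors.

\begin{lemma}\label{l:kron}
Let $k\ge0$, and let $X^m$ be a coefficient.
\begin{itemize}
\item[(i)] $X^mU_k\in\bL$ if $m_j$ is large enough for all mutable $j\ne0,1$.
\item[(ii)] If the pair is special, then $X^mU_k\in\bL$ for every regular $m$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Adjoin roots of $q$ and square roots of the variables. The quantum torus then becomes the tensor product of the algebra of coefficients and the torus generated by $\xi_0=Y_1^{1/2}$ and $\xi_1=Y_0^{-1/2}$. We have $\xi_1\xi_0=v^2\xi_0\xi_1$ for a power $v$ of $q^{1/2}$. The quantum cluster variables obtained by mutating at $0,1$ are coefficient multiples of elements $\xi_j$ satisfying $\xi_{j+1}\xi_{j-1}=1+v^2\xi_j^2$. Fact \ref{f:qin}(iii), applied to this relation, shows that $v^2\in\mathfrak m$.

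The element $\vartheta=\theta Z^{-1/2}$ satisfies $\xi_j\vartheta=v^{-1}\xi_{j+1}+v\xi_{j-1}$. As in \cite[\S6]{BZ}, it follows that
\[
U_kZ^{-k/2}=v^k\xi_1\xi_{-k-1}-v^{k+2}\xi_0\xi_{-k},
\]
because both sides obey the same recursion and agree for $k=-1,0$. For $k\ge1$, the leading monomial of $\xi_{-k}$ has exponents $(1-k,k-2)$ in $(\xi_0,\xi_1)$. So the two terms on the right have leading coefficients $1$ and $v^4$, and
\[
X^mU_k=\langle X_1L\rangle-v^4\langle X_0L'\rangle .
\]
By \eqref{e:k1}, $L$ and $L'$ are the quantizations of $X^mp^{-1}Z^{k+1}x_{-k-1}$ and $X^mp^{-1}Z^{k+1}x_{-k}$.

Suppose that $L$ and $L'$ are cluster monomials, and put $g=m+k(e_1-e_0)$. Fact \ref{f:qin}(iii) gives $X^mU_k\in L_g+\sum\mathfrak m\,L_{g'}$. Bar-invariance forces $X^mU_k=L_g$. This proves (i). It also proves (ii) when $X^mp^{-1}$ is regular, and in that range $n(g)=k(e_0+e_1)$.

By homogeneity and continuity of $n(\cdot)$, the last equality holds for all regular $m$. Hence $L_g$ involves only $Y_0$ and $Y_1$, which commute with all coefficients. So $\langle pL_g\rangle$ is bar-invariant. By Fact \ref{f:qin}(iii), it is the element of $\bL$ of its degree, which we have identified as $\langle p\,X^mU_k\rangle$. Cancelling $p$ gives (ii).
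\end{proof}

\subsection{The weighted projective line of type $(3,3,3)$}
Let $\mathbb X$ be the weighted projective line with coordinate ring $\C[x_1,x_2,x_3]/(x_1^3+x_2^3+x_3^3)$, graded by $\vec x_1,\vec x_2,\vec x_3$ with $\vec c=3\vec x_i$. Let $\sigma$ exchange $x_2$ and $x_3$, and let $\mathcal C$ be the cluster category of $\operatorname{coh}\mathbb X$.

\begin{fact}[\cite{GL1}, \cite{LM}, \cite{BKL}]\label{f:wpl}
\begin{itemize}
\item[(i)] The category $\operatorname{coh}\mathbb X$ is hereditary. Every indecomposable sheaf has a slope in $\mathbb Q\cup\{\infty\}$. Those of slope $\infty$ are the torsion sheaves, which form three tubes of rank $3$ and a family of homogeneous tubes.
\item[(ii)] $\mathcal C$ has the same indecomposable objects, and $\Ext^1_{\mathcal C}(M,N)=\Ext^1(M,N)\oplus\Ext^1(N,M)^*$. Its cluster-tilting objects are the tilting sheaves, that is, the rigid sheaves with $8$ distinct indecomposable summands. Their quivers have no loops or $2$-cycles, and their mutation induces quiver mutation.
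\item[(iii)] The twist by $\vec x_1$ and the tubular mutation at the Auslander--Reiten orbit of $\cO$ generate a group $\Gamma$ of autoequivalences of $\mathcal C$, which acts on slopes through $PSL_2(\Z)$ and surjects onto it.
\end{itemize}
\end{fact}

Both generators of $\Gamma$ commute with $\sigma$ on objects. The tilting sheaf
\[
T^{\rm sq}=\cO\oplus\cO(\vec c)\oplus\bigoplus_{i=1}^3(P_i\oplus P_i'),\qquad P_i=\cO(\vec c)/\cO(\vec x_i),\quad P'_i=\cO(\vec c)/\cO(2\vec x_i),
\]
has the following quiver in $\mathcal C$:
\begin{equation}\label{e:squid}
\cO\Rightarrow\cO(\vec c),\qquad\cO(\vec c)\to P_i\to\cO,\qquad P_i\to P_i'\qquad(i=1,2,3).
\end{equation}
A \emph{squid} is obtained from $T^{\rm sq}$ by twisting with a $\sigma$-invariant line bundle and mutating at a $\sigma$-stable set of the leaves $P'_i$. Its two line bundles form a special Kronecker pair, and each is fixed by $\sigma$. A maximal rigid object of a tube of rank $3$ consists of an object of length $2$ together with its top or its socle. Hence \emph{every $\sigma$-stable basic rigid torsion sheaf is a summand of a squid}.

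Let $\cT$ be the set of $\sigma$-stable basic tilting sheaves. There is no arrow between summands $N$ and $\sigma N$ of such a sheaf, since it would give a $2$-cycle. So mutation along a $\sigma$-orbit is well defined, and makes $\cT$ a graph. The next lemma is an equivariant version of the connectedness theorem in \cite{BKL}.

\begin{lemma}\label{l:conn}
The graph $\cT$ is connected.
\end{lemma}

\begin{proof}
Let $P$ be the sum over the $\sigma$-orbit of an indecomposable rigid torsion sheaf. We first show that the set $\cT_P$ of elements containing $P$ is connected. Write $T'\ge T$ if $\Ext^1(T',T)=0$.

After a twist, $P$ is a sum of sheaves $\cO(\vec c)/\cO(j\vec x_i)$. Let $P^\flat$ be the sum of the non-zero subsheaves of its indecomposable summands. Let $E$ be the sum of those $\cO(\vec x)$, $0\le\vec x\le\vec c$, with $\Ext^1(P,\cO(\vec x))=0$. Then $E(-n\vec c)\oplus P^\flat$ is rigid with $8$ summands, so it lies in $\cT_P$. For a given $T\in\cT_P$ and large $n$ it is $\ge T$, by Serre vanishing and heredity. It therefore suffices to connect $T'$ to $T$ whenever $T'\ge T$ in $\cT_P$.

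Let $\mathcal I(T')$ be the set of indecomposable rigid $N$ with $\Ext^1(T',N)=0=\Ext^1(N,T)$. We claim that it is finite. There are only finitely many indecomposable rigid torsion sheaves. The bundles in $\mathcal I(T')$ lie in the perpendicular category of a simple subsheaf of $P$. This is the category of sheaves on a line of weight type $(2,3,3)$ \cite{GL2}, which has finitely many indecomposable bundles up to twisting by $\vec c$. Since $T$ and $T'$ have bundle summands, only finitely many twists of a given bundle lie in $\mathcal I(T')$. The claim follows.

Suppose $T'\ne T$. We argue as in \cite{HU}. There is an exact sequence $0\to T_1\to T_0\to T\to0$, where $T_0,T_1\in\add T'$ have no common summand and $T_1\neq0$. Take an indecomposable summand $N$ of $T_1$. It is not a summand of $T$, hence not of $P$. Its minimal left $\add(T'/N)$-approximation $N\to B$ is injective, and the cokernel $N'$ is the mutation of $N$. Every map $N\to T$ lifts to $T_0$, so it factors through $B$. Hence $\Ext^1(N',T)=0$, and likewise $\Ext^1(\sigma N',T)=0$. The mutation $T''$ of $T'$ along the orbit of $N$ thus lies in $\cT_P$ and satisfies $T'\ge T''\ge T$. Moreover $\mathcal I(T'')\subset\mathcal I(T')\setminus\{N\}$. By induction, $\cT_P$ is connected.

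Let $\cT_\mu$ be the set of elements of $\cT$ with a summand of slope $\mu$. Any orbit $P$ in the first tube and any orbit in the other two tubes lie in a common squid. So $\cT_\infty$ is connected, and it meets $\cT_0$ in $T^{\rm sq}$. Applying $\Gamma$, every $\cT_\mu$ is connected, and $\cT_\mu$ meets $\cT_{\mu'}$ whenever $\mu,\mu'$ are Farey neighbours. The Farey graph is connected, which proves the lemma.
\end{proof}

\subsection{The dual canonical basis of type $B_3$}

\begin{proposition}\label{p:basis}
Let $\g$ be of type $B_3$. Every element of $\bL$ is a cluster monomial, or equals $X^mU_k$ with $k\ge1$ and $m$ regular, for a special Kronecker pair in some seed $t$. In the second case, $t$ can be chosen so that the pair lifts to a special Kronecker pair of $\sigma$-fixed vertices in $\tilde t$.
\end{proposition}

\begin{proof}
Start with the word $(2,1,3)^3$. In its unfolding, of type $D_4$, the central node contributes two mutable vertices $c_1,c_2$. Each of the three outer nodes contributes two mutable vertices $a_1,a_2$. The arrows are
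\[
c_1\to a_1\to c_2\to a_2,\qquad c_2\to c_1,\qquad a_2\to a_1.
\]
Mutating at the three vertices $a_1$ gives the quiver \eqref{e:squid}, compatibly with $\sigma$. (With the opposite sign of $\tB$, mutate also at the leaves.) We identify this seed with $T^{\rm sq}$. By Lemma \ref{l:conn}, every element of $\cT$ then corresponds to the unfolding of a seed of $\A$.

Take $L_g\in\bL$. For a mutable vertex $j'$ over $j$, put $\tilde g_{j'}=2g_j/|j|$, where $|j|$ is the size of the orbit. By Fact \ref{f:dem}, the map $g\mapsto\tilde g$ commutes with the rule in Fact \ref{f:qin}(ii). Indices of objects of $\mathcal C$ obey the same rule \cite{DK}.

Let $M$ be the cone of a very general morphism in $\add T^{\rm sq}$ with index $\tilde g$. We use the canonical decomposition of general presentations (\cite[Theorem 4.4]{DF}, \cite[\S3]{Pl}). It gives $M=\bigoplus M_l$, where each $M_l$ is indecomposable and very general for its index, the indices are determined by $\tilde g$, and $\Ext^1_{\mathcal C}(M_l,M_{l'})=0$ for $l\neq l'$.

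The orbit of a presentation is dense exactly when its cone is rigid, and only countably many indecomposable sheaves lie outside the homogeneous tubes. Hence each $M_l$ is rigid or lies in a homogeneous tube. Rigid objects are determined by their indices \cite{DK}, and $\tilde g$ is $\sigma$-invariant. So the sum $M^{\rm rig}$ of the rigid summands is $\sigma$-stable.

If $M=M^{\rm rig}$, its Bongartz completion with respect to $T^{\rm sq}$ lies in $\cT$. In the corresponding seed $g$ is regular, so $L_g$ is a cluster monomial.

Otherwise, after applying an element of $\Gamma$, we may assume that some $M_l$ is a homogeneous torsion sheaf. Such a sheaf has extensions with every non-zero bundle, so $M$ is torsion. Choose a squid containing the summands of $M^{\rm rig}$, with line bundles $\mathcal L$ and $\mathcal L(\vec c)$. A homogeneous torsion sheaf of length $k'$ is the cokernel of an injection $\mathcal L^{k'}\to\mathcal L(\vec c)^{k'}$, so its index is $k'(e_1-e_0)$. In the corresponding seed we therefore have $g=m+k(e_1-e_0)$, with $k\ge1$ and $X^m$ a regular coefficient. Lemma \ref{l:kron}(ii) gives $L_g=X^mU_k$.
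\end{proof}

\section{The transition matrices from canonical bases to PBW bases}

\subsection{The main theorem}

\begin{theorem}[Positivity]\label{t:main}
Conditions {\rm(a)}, {\rm(b)}, {\rm(c)} of Theorem \ref{t2} are equivalent. When they hold, the structure constants of the multiplication in the canonical basis lie in $\N[q^{\pm1}]$, and all $\zeta^b_{\mathbf i,\mathbf d}$ lie in $\N[q]$.
\end{theorem}

The proof rests on the following proposition, which occupies the next subsection.

\begin{proposition}\label{p:imag}
The elements $X^mU_k$ of Proposition \ref{p:basis} lie in $\bS$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
In type $B_3$, Theorem \ref{t:cluster} and Propositions \ref{p:basis} and \ref{p:imag} give $\bL\subset\bS$. Both are bases, so $\bL=\bS$. Restricting to weights supported on the nodes $2,3$ gives the same in type $B_2$. With Fact \ref{f:klr}(iii), this proves (a)$\Rightarrow$(b).

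Under (b), the structure constants in (c) are graded multiplicities in convolutions of simple modules. Those of the multiplication are graded multiplicities in convolutions of indecomposable projective modules. Both therefore lie in $\N[q^{\pm1}]$. The implication (c)$\Rightarrow$(a) is Proposition \ref{p:neg}. Finally, (c) and Fact \ref{f:oya} give $\zeta^b_{\mathbf i,\mathbf d}\in\N[q^{\pm1}]\cap\Z[q]=\N[q]$.
\end{proof}

\subsection{Calculations}
Fix $t$ and $\tilde t$ as in Proposition \ref{p:basis}. The element $\tilde\theta$ is $\sigma$-invariant, and at $q=1$ we have $\pi(\tilde\theta)=\theta$ and $\pi(\tilde Z)=Z$. We may multiply $\tilde\theta$ by a $\sigma$-invariant frozen monomial, and rescale $\tilde Z$, $\theta$, $Z$, $p$ and the $x_j$ accordingly. So we may assume that $\tilde\theta\in\tilde\A^\circ$.

By Lemma \ref{l:kron}(ii) and Fact \ref{f:klr}(iii) in type $D_4$, $\tilde\theta$ is the class of a simple module $\tilde L\cong\sigma\tilde L$. The elements $\tilde Z^i\tilde U_k$ are also classes of simple modules. Choose a lattice $\sL$ of $\tilde L$, and put $L=\sL_0$ and $\sR=\sR_{\sL,\sL}$.

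\subsubsection{An action of the symmetric groups}

\begin{lemma}\label{l:iso}
$\sR$ is an isomorphism, and $\sR(z',z)\sR(z,z')$ is a non-zero constant.
\end{lemma}

\begin{proof}
Up to a scalar function, this composite is induced by a central element. By Schur's lemma on $\sL_a\otimes\sL_{a'}$, it is a scalar polynomial $h(z,z')$.

Let $a\ne0$. Since $\tilde\theta^2=\tilde U_2+\tilde Z$, the module $\sL_a\circ\sL_a$ has two non-isomorphic composition factors. It therefore has no non-zero nilpotent endomorphism. As $\sR(a,a)\ne0$, we get $h(a,a)\ne0$, so $\sR(a,a)$ is invertible.

By \eqref{e:twist}, $\sL_\xi\cong\sL_1$ whenever $\xi^4=1$. Hence the substitution $z'\mapsto\xi z'$ does not change the isomorphism class of the family $\sL[z'^{-1}]$. By naturality of $\sU$, the map $\sR(a,\xi a)$ is invertible as well. Together with \eqref{e:generic}, this shows that $\det\sR$ has no zero off the origin. So it is constant, and so is $h$.
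\end{proof}

Rescale $\sR$ so that $h=1$. By the braid relation, $s=\sR(z,z)$ then generates an action of $\mathfrak S_k$ on the convolution power $\sL^{\circ k}$ over $\C[z]$, by automorphisms of degree $0$.

The operator $s$ is not a scalar. Otherwise Lemma \ref{l:spec}(ii) would apply to the lattice $\sL\circ\sL$, whose $R$-matrix is a composite of four copies of $\sR$. Then $L\circ L$ would be simple, although its character is the sum of the characters $\pi(\tilde U_2)$ and $\pi(\tilde Z)$ of two non-zero modules.

The two eigenspaces of $s$ are thus lattices of $\tilde U_2$ and $\tilde Z$. Changing the sign of $\sR$ if necessary, we assume that the $(-1)$-eigenspace $\sD$ is the lattice of $\tilde Z$. Let $\sS^k$ be the $\mathfrak S_k$-invariant part of $\sL^{\circ k}$, with $\sS^{-1}=0$.

\begin{lemma}\label{l:pieri}
The sign representation of $\mathfrak S_3$ does not occur in $\sL^{\circ3}$. For $k\ge1$,
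\begin{equation}\label{e:pieri}
\sL\circ\sS^{k-1}\cong\sS^k\oplus(\sD\circ\sS^{k-2}),
\end{equation}
and $\sS^k$ is a lattice of the simple module of class $\tilde U_k$.
\end{lemma}

\begin{proof}
It suffices to prove the first assertion at $z=1$. There the $(-1)$-eigenspace of $s\circ1$ is $\sD_1\circ\sL_1$, which is simple. If the sign representation occurred, it would fill this eigenspace. The two-dimensional representation would then be absent, and so $s\circ1=1\circ s$.

In that case, consider $s(u_1\otimes u_2)\otimes u_3=u_1\otimes s(u_2\otimes u_3)$ for $u_i\in\sL_1$. The left side involves only shuffles fixing the last block, and the right side only shuffles fixing the first. So both lie in $\sL_1^{\otimes3}$, where the equality forces $s$ to be a scalar. This is a contradiction.

It follows that the partition $(k-2,1,1)$ does not occur in $\sL^{\circ k}$. By Pieri's rule, $\sD\circ\sS^{k-2}$ is the multiplicity space of $(k-1,1)$, and \eqref{e:pieri} holds. The last assertion follows from the recursion defining $\tilde U_k$.
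\end{proof}

Put $D=\sD_0$ and $S_k=\sS^k_0$. At $q=1$ their classes are $Z$ and $U_k$. Since $Z$ is frozen, $D$ is simple, and convolution with $D$ preserves simple modules. We ignore gradings until the last step.

\subsubsection{The possible composition factors}

\begin{lemma}\label{l:factors}
$S_k$ has a composition factor $N_k$ of multiplicity one such that the class of every other composition factor lies in the span of the $Z^iU_{k-2i}$ with $1\le i\le k/2$.
\end{lemma}

\begin{proof}
We work at $q=1$. By \eqref{e:k2} and Theorem \ref{t:cluster}, $x_0U_k$ is the sum of the $k+1$ distinct elements $Z^ix_{k-2i}$ of $\bS$. So each composition factor $N$ satisfies
\[
x_0[N]=\sum_{i\in A_N}Z^ix_{k-2i},
\]
where the non-empty sets $A_N$ partition $\{0,\dots,k\}$. For $i<k/2$, \eqref{e:k2} gives
\begin{equation}\label{e:pair}
Z^ix_{k-2i}+Z^{k-i}x_{2i-k}=x_0Z^i(U_{k-2i}-ZU_{k-2i-2}).
\end{equation}
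If $k$ is even, the middle term is $x_0Z^{k/2}$.

In the seed containing $x_1$ and $x_2$, the class $[N]$ is a Laurent polynomial and $x_0=(x_1^2+p)/x_2$. Modulo $x_0$ we have $\theta\equiv x_2/x_1$ and $x_j\equiv x_1U_{j-1}$. Hence $x_1,x_2,\dots$ are linearly independent modulo $x_0$ over the ring of coefficients. By \eqref{e:pair}, each $A_N$ must be stable under $i\mapsto k-i$. Let $N_k$ be the factor with $0\in A_{N_k}$. Then \eqref{e:pair} gives the assertion for the others.
\end{proof}

\subsubsection{Main calculation}

\begin{lemma}\label{l:simple}
$S_k$ is simple for all $k\ge0$.
\end{lemma}

\begin{proof}
For $k\le1$ this follows from Lemma \ref{l:factors}. Let $k\ge2$, and assume the result for smaller indices. By Lemma \ref{l:factors} and the linear independence of simple classes, every composition factor of $S_k$ other than $N_k$ has the form $N=D^{\circ i}\circ S_{k-2i}$ with $i\ge1$. We claim that $\Hom(N,S_k)=0$.

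Let $\iota:D\to L\circ L$ and $\varpi:L\circ L\to D$ be the inclusion and the projection, so that $\iota\varpi=(1-s)/2$. Put $\epsilon_1=\iota\varpi\circ1$ and $\epsilon_2=1\circ\iota\varpi$ on $L^{\circ3}$. Since the sign representation is absent, $\epsilon_1\epsilon_2\epsilon_1=\epsilon_1/4$. Therefore
\[
\kappa=(1_L\circ\varpi)(\iota\circ1_L):D\circ L\to L\circ D
\]
is injective. For $\phi:N\to L\circ S_{k-1}$, put $\phi^\flat=(\varpi\circ1)(1_L\circ\phi):L\circ N\to D\circ S_{k-1}$. Then
\[
(1_L\circ\phi^\flat)(\iota\circ1_N)=(\kappa\circ1)(1_D\circ\phi).
\]
So $\phi\mapsto\phi^\flat$ is an injection
\[
\Hom(N,L\circ S_{k-1})\hookrightarrow\Hom(L\circ N,D\circ S_{k-1}).
\]
By \eqref{e:pieri} and the induction hypothesis, $L\circ N$ is the direct sum of $D^{\circ i}\circ S_{k-2i+1}$ and $D^{\circ(i+1)}\circ S_{k-2i-1}$, each simple or zero. Thus the right side has dimension $1$ if $i=1$, and $0$ otherwise. By \eqref{e:pieri}, the left side is $\Hom(N,S_k)\oplus\Hom(N,D\circ S_{k-2})$. The second summand already has this dimension, which proves the claim.

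Hence the socle of $S_k$ is $N_k$. The dual of $L\circ S_{k-1}$ is $S_{k-1}\circ L$, which is isomorphic to $L\circ S_{k-1}$ by a permutation. Cancelling the self-dual summand $D\circ S_{k-2}$ shows that $S_k$ is self-dual, so its head is also $N_k$. Since $N_k$ has multiplicity one, $S_k=N_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:imag}]
Shift the simple modules $S_k$ so that they are self-dual. Lemma \ref{l:quant} gives $[L]=\theta$. Assume that $[S_j]=U_j$ for $j<k$. By \eqref{e:pieri}, $\theta U_{k-1}=q^a[S_k]+q^{a'}ZU_{k-2}$ for some $a,a'$. The left side is bar-invariant, so $a=a'=0$ and $[S_k]=U_k$.

Finally, let $X^m$ be a regular coefficient, whose frozen exponents we may take to be non-negative. As in the proof of Theorem \ref{t:cluster}, it is the class of a real simple module $\sM_0$, where $\sM$ is a lattice of a regular coefficient $\tilde M$ of $\tilde t$. By Lemma \ref{l:kron}(ii) in type $D_4$, the product of $\tilde M$ with the $\sigma$-invariant element $\tilde U_k$ is simple. Lemma \ref{l:spec}(i) then gives an isomorphism $\sM_0\circ S_k\to S_k\circ\sM_0$.

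The lattice $\sM$ is an affinization in the sense of \cite{KP}, because the dots have non-zero eigenvalues on $\sM_1$. For a real simple module $M$ with an affinization and a simple module $N$, every non-zero homomorphism $M\circ N\to N\circ M$ has simple image \cite[\S2]{KP}. Hence $\sM_0\circ S_k$ is simple, that is, $X^mU_k\in\bS$.
\end{proof}

\appendix
\section{Negative structure constants}

\begin{proposition}\label{p:neg}
If $\g$ is of type $B_n$ $(n\ge4)$, $C_n$ $(n\ge3)$, $F_4$ or $G_2$, then some product of two dual canonical basis elements has a coefficient equal to $-1$ at $q=1$.
\end{proposition}

\begin{proof}
We first find a seed with mutable vertices $0,1,2$ such that
\begin{equation}\label{e:tri}
b_{01}=-b_{10}=2,\qquad b_{20}=-b_{21}=1,\qquad b_{12}=-b_{02}=r .
\end{equation}
The diagram of $\g$ contains $G_2$, $C_3$ or $B_4$. Take a reduced word of $w_0$ beginning with the word below, written in the numbering of that subdiagram. Vertices are named by their positions in the word.
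\begin{itemize}
\item $G_2$, word $(1,2,1,2,1)$. The vertices $1,2,3$ form a triangle $1\to2\to3\to1$. Mutate at $2$, and take $(1,3,2)$ as $(0,1,2)$.
\item $C_3$, word $(2,1,3,2,1,3,2)$. The arrows are $1\to2\to4$, $1\to3\to4$ and $4\to1$. Mutate at $2$ and $3$, and take $(1,4,3)$.
\item $B_4$, word $(4,3,4,2,3,4,1,2,3,4)$. The vertices $1,2,5,6$ form the full subquiver $1\to2\leftarrow5\to6$. Mutate at $5,2,6,5$ in this order, and take $(1,6,5)$.
\end{itemize}
In each case \eqref{e:tri} holds.

Now set $q=1$. Mutate at $2,0,1,2$ if $r=2$, and at $2,0,1,2,0,2$ if $r=3$. Let $y$ be the last new variable. We compute with the recursions for $F$-polynomials and $g$-vectors in \cite{FZ}. The first two $F$-polynomials are $F_1=1+Y_2$ and $F_2=1+Y_2+Y_0Y_2$. For $r=2$ the others are
\[
F_3=1+Y_1F_1,\qquad F_y=(F_2^2+Y_0^2Y_2F_3^2)/F_1 .
\]
For $r=3$ they are
\[
F_3=1+Y_1F_2,\qquad F_4=(F_2^3+Y_0^3Y_2^2)/F_1,
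\]
\[
F_5=(F_4+Y_0^2Y_2F_3)/F_2,\qquad F_y=(F_5^3+Y_0^3Y_2F_3^3)/F_4 .
\]
In both cases the degree of $y$ has entries $(0,0,-1)$ at the vertices $0,1,2$. Expanding, with $\Phi=1+Y_0+Y_0Y_1$, we obtain
\[
F_y=1+Y_2\bigl(\Phi^r-rY_0Y_1\Phi^{r-2}\bigr)+Y_2^2(Y_0Y_1)^r .
\]
In the notation of Definition \ref{d:kron}, $\theta=(X_1/X_0)\Phi$ and $Z=(X_1/X_0)^2Y_0Y_1$. By \eqref{e:tri}, $Y_2=(X_1/X_0)^rp'$ for a coefficient $p'$. Therefore
\[
y=C\,\bigl(1+p'U_r-p'ZU_{r-2}+p'^{\,2}Z^r\bigr)
\]
for a coefficient $C$.

Multiply this by a coefficient $X^m$ with large exponents. The left side becomes a product of two cluster monomials. By Lemma \ref{l:kron}(i), the four terms on the right become elements of $\bL$ up to sign. They are distinct because $\tB$ has full rank, and the third has the sign $-1$.
\end{proof}

\end{document}
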